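\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}\def\bE{\mathbf{E}}
\def\cO{\mathcal{O}}\def\cH{\mathcal{H}}\def\cB{\mathcal{B}}
\def\cL{\mathcal{L}}\def\cG{\mathcal{G}}\def\cK{\mathcal{K}}
\def\fm{\mathfrak{m}}\def\fa{\mathfrak{a}}\def\sC{\mathsf{C}}
\def\di{\partial}\def\ep{\epsilon}\def\tX{{\tilde X}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\title{The corrected Durfee inequality in dimensions four, five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Kerner and N\'emethi disproved Durfee's bound for complete intersections.
In its place they conjectured $\mu\ge C_{n,r}p_g$ for singularities of
dimension $n\ge3$ and codimension $r$, with an asymptotically sharp constant
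$C_{n,r}$. We prove this for all isolated complete intersection singularities
of dimension $4$, $5$ and $6$, and in every dimension $n\ge7$ once the
embedding codimension is at least $3n\log n$. The proof goes through
positive characteristic.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,0)\subset(\C^N,0)$ be a singular isolated complete intersection germ
(ICIS) of dimension $n$ and codimension $r=N-n$. We compare two of its
invariants:

\vspace{2mm}

\noindent$\bullet$ the Milnor number $\mu$, the middle Betti number of a
smoothing;\\
$\bullet$ the geometric genus $p_g$, the number of conditions for an $n$-form
on $X\setminus\{0\}$ to extend over a resolution.

\vspace{2mm}

For surfaces Durfee \cite{Durfee} expected $\mu\ge6p_g$. Kerner and N\'emethi
\cite{KN1} found that cones violate this in each codimension $r\ge2$, and
their examples led them to the following prediction.

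\vspace{2mm}

{\bf Conjecture} \cite{KN1}. {\em If $n\ge3$ then $\mu\ge C_{n,r}\,p_g$, where}
$$C_{n,r}=\binom{N-1}{n}\Big/\sum_{k_1+\dots+k_r=n}\ \prod_{i=1}^r
\frac1{(k_i+1)!}.$$

Cones over $r$ forms of the same large degree show that no bigger constant is
possible. The closest earlier results are these:

\vspace{2mm}

\cite{KN1,KN2} treat homogeneous complete intersections,

\cite{KN3} treats Newton non-degenerate ones with large diagrams,

\cite{KoN,Enokizono} prove that the signature is negative for hypersurface and
for complete intersection surface singularities, respectively,

\cite{LYZ} proves $\mu>(n+1)!\,p_g$ for all isolated hypersurface
singularities of dimension $n\ge3$, which is the case $r=1$.

\vspace{2mm}

Our result puts no condition on the equations.

\vspace{2mm}

{\bf Theorem.} {\em The inequality $\mu>C_{n,r}\,p_g$ holds\\
$\bullet$ for every ICIS of dimension $n=4,5,6$, in any codimension;\\
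$\bullet$ for every ICIS of dimension $n\ge7$ and embedding codimension
$r\ge3n\log n$.}

\vspace{2mm}

This is not the whole conjecture. We do not settle $n=3$, nor $n\ge7$ with
$2\le r<3n\log n$.

Here is the plan. Modulo a large prime $p$, the derivatives of
$(f_1\cdots f_r)^{p-1}$ bound $p_g$ by a colength of the Jacobian module,
summed over a {\em cube} of pole orders. The same sum over a {\em simplex}
gives $\mu+\mu'$, where $\mu'$ is the Milnor number of a generic hyperplane
section. The comparison of the two sums in \S\ref{Sec.Cube} produces exactly
the constant $C_{n,r}$. The main difficulty is to remove $\mu'$. In
\S\ref{Sec.Blowup} we find additional elements of low pole order, where the
simplex still lies almost inside the cube. In \S\ref{Sec.Cartier} we carry
them to all higher orders and estimate the cost of using them. In
\S\ref{Sec.Proof} we check that the net gain exceeds $\mu'$.

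For $r=1$, the Cartier operator and logarithmic operators on the first blowup
are the tools of Liu, Yau and Zhang \cite{LYZ}, who also report a Frobenius
count due to Du. Proposition \ref{P.Lift} is akin to their Lemma 4.1. For
$r=1$ the cube and the simplex coincide, so the problem of passing between
them does not arise there. Lemma \ref{L.Mink} adapts the method of
\cite{KK,HJ}.

\section{Background}
We may take $X=\{f_1=\dots=f_r=0\}$ with polynomial $f_i$. By
\cite[Lemma 4.1]{KN1}, $C_{n,r}$ is non-increasing in $r$ and
$C_{n,r}\ge2^n$. So we assume $f_i\in\fm^2$, and by \cite[Theorem 1]{LYZ} we
assume $r\ge2$. Write $\cO$ and $R$ for the local rings of $\C^N$ and $X$ at
the origin, and $\ell$ for length.

\subsection{The Jacobian module}
Let $\mu_d$ be the Milnor number of a generic $d$-dimensional linear section
of $X$, and $\mu_{-1}=1$. Put
$$e_d=\mu_d+\mu_{d-1},\qquad \hat e_d=e_d\Big/\binom{d+r-1}{d},\qquad
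\theta_d=\frac{\hat e_{d-1}}{\hat e_d},\qquad V_d(j)=\hat e_d\frac{j^d}{d!},$$
and $\theta=\theta_{n-1}$. For $d\ge1$ the L\^e--Greuel formula identifies
$e_d$ with the Buchsbaum--Rim multiplicity of the Jacobian module of the
section \cite{Gaffney}.

Take generic linear coordinates and set $z=x_N$, $y=x_{N-1}$. One prime
denotes reduction modulo $z$, and two primes reduction modulo $(z,y)$.
Consider the algebras, graded by the degree in $t$,
$$B=R[\xi_1,\dots,\xi_{N-1}]\subset A=R[t_1,\dots,t_r],\qquad
\xi_i=\sum_h t_h\,\di_if_h .$$
By genericity $\xi_N$ is integral over $B$. Thus
$\ell(A_i/B_i)\sim V_n(i)\rk A_i$ and
$\ell(A'_i/B'_i)\sim V_{n-1}(i)\rk A_i$, while $\ell(A''_i/B''_i)$ is
asymptotically at most $V_{n-2}(i)\rk A_i$.

\subsection{The constant}
Let $S$ be a sum of $r$ independent variables uniform on $[0,1]$. Let $\phi$
be its density and $M_d=\E S^d$. The denominator of $C_{n,r}$ equals $M_n/n!$,
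so
$$v_d:=\int V_d\,\phi=e_d/C_{d,r}.$$
Therefore $\mu>C_{n,r}p_g$ is equivalent to
\begin{equation}\label{goal}
\delta>\kappa\,\frac{\mu_{n-1}}{e_{n-1}},\qquad\text{where}\quad
\delta:=\frac{v_n-p_g}{v_{n-1}},\quad \kappa:=\frac{M_n}{(N-1)M_{n-1}} .
\end{equation}
Put $\Sigma_j=\{a\in\R_{\ge0}^r:|a|=j\}$ and $Q_j=\Sigma_j\cap[0,1]^r$. The
proportion of $\Sigma_j$ occupied by $Q_j$ is
$\eta(j)=(r-1)!\,\phi(j)/j^{r-1}$. It is non-increasing, and
\begin{equation}\label{eta}
1-\eta(j)\le r(1-1/j)_+^{r-1},\quad\text{with equality for } j\le2 .
\end{equation}
If $F$ has a convex derivative, then
\begin{equation}\label{stein}
\E\big[(S-\tfrac r2)F(S)\big]\le\tfrac r{12}\,\E\,\tfrac{dF}{dS}(S).
\end{equation}
To see this, integrate by parts in each summand of $S$, and use that a convex
function on $[0,1]$ has mean for the density $6a(1-a)$ at most its uniform
mean. Taking $F=S^{n-1}$ gives $\kappa\le\frac{3r+n-1}{6(N-1)}<\frac12$.

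\subsection{Reduction modulo $p$}
Fix a projective log resolution $\tX\to X$ of $\fm$. Let $\omega_0$ be the
residue form, which generates $\omega_X$. The ideal
$\fa=\{h\in\cO: h\omega_0\text{ is regular on }\tX\}$ has colength $p_g$. Put
$$q=\ell\big(\cO/(\fa,z)\big)=\ell\big((\fa:z)/\fa\big).$$
We spread out these data, and the graded sheaves of \S\ref{Sec.Blowup}, over a
finitely generated subring of $\C$. We then reduce at closed points of
characteristic $p\to\infty$, keeping the notation. By generic freeness we may
assume that $p_g$, $q$ and all the lengths above are unchanged. (For
$\ell(A_i/B_i)$, apply it to the associated graded ring of the ideal $B_1A$.)

Constants $c$, and those in $O(\cdot)$, do not depend on $p$. We write
$\lesssim$ for an inequality up to an error tending to $0$ as $p\to\infty$,
and $[j]=\lfloor pj\rfloor$. The errors will be bounded, so such inequalities
can be integrated.

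Let $\bar A=A/(t_1^p,\dots,t_r^p)$. A bar also denotes images in $\bar A$. The
{\em mean colength} of a graded submodule $W\subset A$ is
$$\psi_W(j)=\frac{\ell(A_{[j]}/W_{[j]})}{p^n\rk A_{[j]}} .$$
We use the same definition in $\bar A$, and, with $p^{n-1}$, in $A'$ and
$\bar A'$. Note that $\rk\bar A_{[j]}\sim p^{r-1}\phi(j)$.

\subsection{Poles along $X$}
Let $\cH=\cO[t]/\sum_h(\di_{t_h}+f_h)\cO[t]$, with $\di_i$ acting as
$\di_i+\xi_i$. Let $P_i$ be its filtration by the degree in $t$. Since the
$f_h$ form a regular sequence, $\gr\cH=A$. Over $\C$, sending $t^a$ to
$(\di/\di f)^a(f_1\cdots f_r)^{-1}$ identifies $\cH$ with the regular
holonomic module $H^r_X(\cO)$. In characteristic $p$ there is a surjection
$$\cH\to\bar\cH:=\cO/(f_1^p,\dots,f_r^p),\qquad
t^a\mapsto(\di/\di f)^a(f_1\cdots f_r)^{p-1},$$
which commutes with the $\di_i$. For the image filtration $\bar P_i$ one has
$\gr\bar\cH=\bar A$.

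\section{The cube and the simplex}\label{Sec.Cube}
This section needs only $n\ge2$, so it also applies to the sections of $X$ of
dimension at least two.

\begin{Lemma}\label{L.Mink}
Uniformly for ideals $I,J\subset R$ containing $\fm^{cp}$,
$$\ell(R/IJ)^{1/n}\le\ell(R/I)^{1/n}+\ell(R/J)^{1/n}+o(p).$$
\end{Lemma}
\begin{proof}
An exceptional prime divisor of $\tX$, with a flag of ample sections in it,
defines a valuation $\nu=(\nu_1,\dots,\nu_n)$ with value group $\Z^n$ and
one-dimensional leaves. One has $|\nu|\le c\nu_1$, and Izumi's inequality
$\nu_1\le c\ord_\fm$. Both follow from intersection numbers on $\tX$ and the
finiteness of the normalized Rees algebra of $\fm$, so they persist modulo
$p$. Hence $\ell(R/I)=\#(\nu(R)\setminus\nu(I))$, and the points counted have
size $O(p)$; cf. \cite{KK}.

Let $K$ be the closed cone spanned by $\nu(R)$ over $\C$. Any finite set of
values persists for large $p$. So $\nu(R)$ modulo $p$ eventually contains all
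lattice points of $pK_0$, for each compact $K_0\subset\operatorname{int}K$.
The colength of $\{\nu_1\ge i\}$ cannot grow under reduction. Thus, in a ball
of radius $O(p)$, the sets $\nu(R)$ and $K\cap\Z^n$ differ by $o(p^n)$ points.

Take sequences of ideals $I,J$ and a non-principal ultrafilter on the primes.
Let $\Gamma_I$ be the set of those limits of $\nu(h_p)/p$, $h_p\in I$, which
lie in $K$. Then $\Gamma_I+K\subset\Gamma_I$ and
$\Gamma_I+\Gamma_J\subset\Gamma_{IJ}$. Near a point outside $\Gamma_I$ there
are eventually no points of $\nu(I)/p$. Near a point of
$\Gamma_I+\operatorname{int}K$ all points of $\Z^n/p$ eventually belong to it.
Each interior ray of $K$ contains at most one point of neither kind. Therefore
$$\lim\ell(R/I)/p^n=\operatorname{vol}(K\setminus\Gamma_I)
=\tfrac1n\textstyle\int\varrho_I^n,$$
where $\varrho_I$ is the distance from $0$ to $\Gamma_I$ along a ray. Since
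$\varrho_{IJ}\le\varrho_I+\varrho_J$, the triangle inequality in $L^n$
finishes the proof.
\end{proof}

\begin{Lemma}\label{L.Couple}
Let $0\le j<k<r$. There are random points $a,b$, uniform on $Q_j$ and $Q_k$
respectively, such that $\E F(b-a)$ is at most the mean of $F$ on
$\Sigma_{k-j}$, for every convex $F$. In particular $b-a$ almost surely has
positive coordinates.
\end{Lemma}
\begin{proof}
Start with any joint distribution and put $d=b-a$. Choose two indices at
random, say $1$ and $2$. With the sum $a_1+a_2$ and the other coordinates
fixed, $a_1$ ranges over an interval of half-length
$w(a)=\frac12\min(a_1+a_2,2-a_1-a_2)$. Resample
$$a_1:=\tfrac12(a_1+a_2)+u\,w(a),\qquad b_1:=\tfrac12(b_1+b_2)+u\,w(b),$$
with a common $u$ uniform on $[-1,1]$, keeping both sums. The marginals do not
change. Since $|w(b)-w(a)|\le\frac12|d_1+d_2|$, the new $d_1$ is uniform on a
concentric subinterval of the segment from $0$ to $d_1+d_2$.

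Let $\mathsf T$ be the Markov operator which chooses two indices at random and
resamples $d$ on the whole of that segment. It preserves convexity, and the
new value of $\E F(d)$ is at most the old value of $\E\,\mathsf TF(d)$. After
$m$ steps we get the bound $\E\,\mathsf T^mF(d)$. The uniform measure on
$\Sigma_{k-j}$ is stationary for $\mathsf T$. The mean square distance between
two trajectories driven by the same choices is multiplied at each step by at
most $1-\frac2{3r}$. So $\mathsf T^mF$ tends to the mean of $F$ on
$\Sigma_{k-j}$, and any weak limit of our joint distributions works. For the
last claim approximate $-\sum\log d_i$ from below by finite convex functions.
\end{proof}

\begin{Proposition}\label{P.Cube}
(1) Let $W$ be a graded $B$-module with $B\subset W\subset A$, or with
$\bar B\subset W\subset\bar A$. For $0\le j<k$ (and $k<r$ in the second case),
uniformly in $W$,
$$\psi_W(k)^{1/n}\lesssim\psi_W(j)^{1/n}+V_n(k-j)^{1/n}.$$
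In particular $\psi_W\lesssim V_n$.

(2) Let $i=[j]$ and $l/p\to\sigma>0$. If $W\subset(B_i:z^l)\subset A_i$ has
finite colength, then
$$\frac{\ell(\bar A_i/\bar W)}{p^n\rk A_i}\lesssim
\frac{\ell(A_i/W)}{p^n\rk A_i}-(1-\eta(j))\big(V_n(j)-\sigma V_{n-1}(j)\big).$$
\end{Proposition}
\begin{proof}
Order the monomials $t^a$ lexicographically. For a submodule $W$ let
$W_a\subset R$ be the ideal of leading coefficients at $t^a$. In each degree
the colength of $W$ is $\sum_a\ell(R/W_a)$.

Let $I_{a,l}$ be these ideals for $(B:z^l)$. Then
$I_{a,l}I_{b,m}\subset I_{a+b,l+m}$ and $I_{a,l}\supset\fm^{c|a|}$. It is
enough to argue along an arbitrary non-principal ultrafilter. By Lemma
\ref{L.Mink} the function
$$\lambda(a,\sigma)=\lim p^{-1}\ell(R/I_{[a],[\sigma]})^{1/n}$$
is subadditive. Up to $o(1)$, the terms of this limit become non-increasing in
every variable after we subtract $c|a|$. So sums over $a$ pass to integrals.
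The homogenization $\lambda^*(a,\sigma)=\inf_m\lambda(ma,m\sigma)/m$ is
convex, and $\lambda^*\le\lambda$. We have
\begin{equation}\label{colon}
\ell\big(A_i/(B_i:z^l)\big)=\ell(A_i/B_i)-\ell\big(A_i/(B_i+z^lA_i)\big)
\ge\ell(A_i/B_i)-l\cdot\ell(A'_i/B'_i).
\end{equation}
Hence the mean of $\lambda^*(\cdot,\sigma)^n$ on $\Sigma_j$ is at least
$V_n(j)-\sigma V_{n-1}(j)$. For $\sigma=0$ the functions $\lambda^n$ and
$(\lambda^*)^n$ have the same integral over $\{|a|\le j\}$. So they agree in
the open orthant, and their mean on $\Sigma_j$ is $V_n(j)$.

(1) We have $W_aI_{b-a,0}\subset W_b$. In the case of $\bar A$, approximate
the joint distribution of Lemma \ref{L.Couple} by joint distributions of
uniformly chosen monomials of degrees $[j]$ and $[k]$. Lemma \ref{L.Mink} and
the triangle inequality in $L^n$ give
$$\psi_W(k)^{1/n}\lesssim\psi_W(j)^{1/n}+\big(\E\lambda^*(b-a,0)^n\big)^{1/n}
\le\psi_W(j)^{1/n}+V_n(k-j)^{1/n}.$$
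In the case of $A$, take $b$ uniform on $\Sigma_k$ and $a=jb/k$.

(2) If all $a_h<p$ then $\bar W_a\supset W_a$. For the other $a$ we use
$W_a\subset I_{a,l}$. Thus
$$\ell(\bar A_i/\bar W)\le\ell(A_i/W)-\sum_{|a|=i,\ \max a_h\ge p}
\ell(R/I_{a,l}).$$
By Lemma \ref{L.Couple}, applied to $Q_0$ and $Q_j$, the mean of the convex
function $\lambda^*(\cdot,\sigma)^n$ on $Q_j$ is at most its mean on
$\Sigma_j$. So its mean on $\Sigma_j\setminus Q_j$ is at least
$V_n(j)-\sigma V_{n-1}(j)$.
\end{proof}

\section{The gain on the blowup}\label{Sec.Blowup}
Let $Y\to\operatorname{Spec}\cO$ be the blowup of the origin, with exceptional
divisor $E$. Let $\cB=\bigoplus\cB_i$ be the sheaf of algebras generated by
$\xi_1,\dots,\xi_N$ on the strict transform of $X$. By normality
$H^0(\cB_i(lE))\subset A_i$. Put
$$\gamma_i(l)=\ell\big(A_i/H^0(\cB_i(lE))\big)+h^1(\cB_i(lE)),\qquad
G_\theta(j,\sigma)=\int_0^\sigma\Big(1-\frac{\theta u}{j}\Big)_+^{n-1}du .$$
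The modules $H^0(\cB)/B$ and $H^1(\cB)$ are finite over $B$ and killed by some
$\fm^c$. Since $\dim B/\fm B\le N-1$, it follows that
\begin{equation}\label{start}
\gamma_i(0)=\ell(A_i/B_i)+O(i^{N-2}),\qquad
H^0(\cB_i(lE))\subset(B_i:z^{l+c}).
\end{equation}

\begin{Lemma}\label{L.Gamma}
For $n\ge2$, $j>0$ and $\sigma\ge0$,
$$\frac{\gamma_{[j]}([\sigma])}{p^n\rk A_{[j]}}\lesssim
V_n(j)-G_\theta(j,\sigma)V_{n-1}(j).$$
\end{Lemma}
\begin{proof}
Consider the exact sequence
$$0\to\cB_i((l+1)E)\xrightarrow{z}\cB_i(lE)\to\cB'_i(lE)\to0 .$$
A generic hyperplane avoids the finitely many associated points of
$\cB/\cB(-E)$. So $\cB'$ has no sections supported on $E$. Let $I$ be the
image of $H^0(\cB_i(lE))$ in $H^0(\cB'_i(lE))$. When $l$ grows by one, the
first term of $\gamma_i$ drops by $\ell(A'_i/I)$. The second grows by at most
$\ell(H^0(\cB'_i(lE))/I)$. For $n\ge3$, arguing as in \eqref{start}, we get
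$$\gamma_i(l)-\gamma_i(l+1)\ge\ell\big(A'_i/H^0(\cB'_i(lE))\big)
\ge\ell\big(A'_i/(B'_i:y^{l+c})\big).$$
Let $l=[u]$, and let $\psi$ be the mean colength of $(B':y^{l+c})$. As in
\eqref{colon}, $\psi(k)\gtrsim V_{n-1}(k)-uV_{n-2}(k)$. Proposition
\ref{P.Cube}(1) gives
$$\psi(j)^{1/(n-1)}\gtrsim\psi(k)^{1/(n-1)}-V_{n-1}(k-j)^{1/(n-1)}.$$
Letting $k\to\infty$ we obtain
$\psi(j)\gtrsim V_{n-1}(j)(1-\theta u/j)_+^{n-1}$. Now sum over $l$ and use
\eqref{start}.

For $n=2$ the section is a curve. Then
$\ell(A'_i/I)-\ell(H^0(\cB'_i(lE))/I)$ equals
$\ell(A'_i/B'_i)-l\,e_0\rk A_i+O(i^{r-1})$. This gives the same estimate while
$\theta u\le j$, which is the only range used for $n=2$. For larger $u$ we
read the lemma, when $n=2$, without the positive part in $G_\theta$.
\end{proof}

\begin{Corollary}\label{C.Mu}
One has $\theta_n\le\dots\le\theta_1\le1$. Moreover,
$\mu_{n-1}/e_{n-1}\le1-\theta\beta$, where
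$$\beta=\frac{n-1}{N+n-3}\ \text{ if $r\ge3$ or $(n,r)=(4,2),(6,2)$},\qquad
\beta=\frac25\ \text{ if }(n,r)=(5,2).$$
\end{Corollary}
\begin{proof}
Take $\sigma=j/\theta$ in Lemma \ref{L.Gamma}. Since $\gamma\ge0$, we get
$\theta_n\le\theta_{n-1}$. The same applies to the sections of $X$. Also
$e_1\ge re_0$, because the Jacobian matrix has entries in $\fm$.

The numbers $\rho_d=\mu_d/e_d$ satisfy
$\rho_d=1-\theta_d\frac d{d+r-1}\rho_{d-1}$. Suppose that
$\frac{d-1}{d+r-2}\rho_{d-2}\ge b$ for some $b\le\frac12$. Then
$\theta_d\rho_{d-1}\le\theta_{d-1}(1-b\theta_{d-1})\le1-b$, so
$$\rho_d\ge1-\tfrac d{d+r-1}(1-b).$$
We start from $\rho_0\ge1-2^{-r}$ and $\rho_1\ge1-1/r$. For $r\ge3$ induction
gives $\rho_d\ge\frac{d+r}{2d+r+1}$; the inductive step reduces to
$(r-2)^2\ge1$. For $r=2$ we get $\rho_2\ge\frac7{12}$, $\rho_3\ge\frac12$ and
$\rho_4\ge\frac{11}{20}$. Insert these in
$\rho_{n-1}=1-\theta\frac{n-1}{N-2}\rho_{n-2}$.
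\end{proof}

Next we lift sections of $\cB$ to $\cH$. Put
$L_i=\sum_{|\alpha|\le i}\fm^{|\alpha|}\di^\alpha1\subset P_i$.

\begin{Proposition}\label{P.Lift}
Let $m\le l=O(p)$. There are submodules $W_i\subset(B_i:z^{l-i+c})$, for
$0\le i\le m$, such that
$$\sum_{i\le m}\ell(A_i/W_i)\le\sum_{i\le m}\gamma_i(l-i)+O(p^{N-1}),$$
and each element of $W_i$ is the class of some $w\in P_i$ with
$z^bw\in\fm^{b-l}L_i$ for $b\gg0$.
\end{Proposition}
\begin{proof}
We use a theorem of Ginsburg \cite{Ginsburg}, see also
\cite[Theorem 1.6]{Wu}. Let $\mathcal M$ be a regular holonomic module on the
complement of a normal crossing divisor $E$ in a smooth complex variety $Y$.
Let $\cL$ be a coherent $\mathcal D_Y(\log E)$-module extending $\mathcal M$,
with no sections supported on $E$. The theorem says that the characteristic
variety of $\cL$ in $T^*Y(\log E)$ is the closure of that of $\mathcal M$.

Over $\C$, let $\cL_i$ be the sheaf on $Y$ generated by $L_i$ inside the
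direct image of $\cH|_{Y\setminus E}$. The fields $x_h\di_i$ generate the
logarithmic tangent sheaf. So the $\cL_i$ form a good filtration of a module
$\cL$ as above. The quotients $\cG_i=\cL_i/\cL_{i-1}$ fit into exact sequences
$$0\to\cK_i\to\cG_i\to\cB_i(-iE)\to0,$$
and $\cK=\bigoplus\cK_i$ lives over $E$, since $X\setminus\{0\}$ is smooth. By
the theorem, the support of $\cK$ is a cone of dimension at most $N-1$.

Make these graded sheaves flat over the base and reduce them, together with
the $\cL_i$. Up to a finite filtration, $\cK$ defines a fixed family of
sheaves of dimension at most $N-2$ on $E\times\mathbb P^{N-1}$. Hence
$h^1(\cK_i(lE))=O(p^{N-2})$.

A section of $\cL_i(lE)$ gives an element $w\in P_i$, because $P_i$ has depth
at least two. For $b\gg0$ the sections of $\cL_i((l-b)E)$ come from
$\fm^{b-l}L_i$, so $z^bw\in\fm^{b-l}L_i$. Let $W_i$ be the image of
$H^0(\cL_i(lE))$ in $A_i$. It lies in $H^0(\cB_i((l-i)E))$, hence in
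$(B_i:z^{l-i+c})$. Let $d_i$ be the length of the image of
$H^0(\cG_i(lE))\to H^1(\cL_{i-1}(lE))$. The long exact sequences give
\begin{gather*}
\ell(A_i/W_i)+h^1(\cG_i(lE))\le\gamma_i(l-i)+h^1(\cK_i(lE))+d_i,\\
d_i\le h^1(\cG_i(lE))+h^1(\cL_{i-1}(lE))-h^1(\cL_i(lE)).
\end{gather*}
Add these inequalities for $i\le m$.
\end{proof}

\section{The Cartier operator}\label{Sec.Cartier}
Write $h\in\cO$ as $\sum h_\alpha^px^\alpha$ with $\alpha\in[0,p)^N$, and put
$\sC(h)=h_{(p-1,\dots,p-1)}\,\omega_0$. Then $\sC(g^ph)=g\,\sC(h)$ and
$\sC(\di_ih)=0$. By adjunction, the Cartier operator of $X$ sends $g\omega_0$
to $\sC(g(f_1\cdots f_r)^{p-1})$, cf. \cite{Fedder}. The Frobenius power of
$\fa$ is
$$T=\{h:h_\alpha\in\fa\text{ for all }\alpha\}
=\{h:\sC(gh)\text{ is regular on $\tX$ for all }g\}.$$
Put $T_i=(T:z^i)$ and $T^*=T_{p-1}$. Thus $h\in T^*$ means that
$h_\alpha\in\fa$ when $\alpha_N=0$, and $zh_\alpha\in\fa$ otherwise. This
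shows:

\vspace{2mm}

\noindent$\bullet$ $\ell(\cO/T^*)\ge p^N(p_g-q)$;\\
$\bullet$ the image $T'$ of $T^*$ in $\cO'$ has colength $p^{N-1}q$;\\
$\bullet$ $T^*$ and $T'$ are stable under $\di_1,\dots,\di_{N-1}$.

\vspace{2mm}

Fix $c_0$ with $z^{c_0}\in\fa$. The Cartier operator preserves regular forms
on $\tX$, so $(f_1\cdots f_r)^{p-1}\in T_{c_0}\subset T^*$. Let $v$ run over
the orders of vanishing along the exceptional divisors of $\tX$. By genericity
$v(z)=v(\fm)$. For $l\in\Z$ define the ideal
$$U^l=\big\{h:\ p\,\big(v(\sC(gh))+1\big)>v(\fm)(\ord_\fm g-l-c_0)
\ \text{ for all $v$ and all }0\ne g\in\cO\big\}.$$
All these ideals contain the $f_i^p$, so we view them in $\bar\cH$.

\begin{Lemma}\label{L.U}
(1) \ $(f_1\cdots f_r)^{p-1}\in U^0$, \ $\fm U^l\subset U^{l-1}$, \
$\di_iU^l\subset U^{l+1}$ \ and \ $(U^l:z)\subset U^{l+1}$.

(2) \ $\ell\big((U^l\cap T_{i+1})/(U^l\cap T_i)\big)\le
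q\cdot\#\{\alpha\in[0,p)^{N-1}:|\alpha|<l-i+c_0\}$.
\end{Lemma}
\begin{proof}
(1) The Cartier operator takes a form of order at least $m\ge0$ along a
divisor to a form of order at least $\lfloor m/p\rfloor$. Hence
$z^{c_0}(f_1\cdots f_r)^{p-1}\in U^{-c_0}$, and the first claim follows from
the last. The second is clear. The third follows from
$\sC(g\,\di_ih)=-\sC(h\,\di_ig)$, and the last from
$z\,\sC(gh)=\sC(gz^{p-1}\cdot zh)$.

(2) The class of $h\in T_{i+1}$ modulo $T_i$ is determined by the classes of
$\sC(x^\alpha z^ih)$ in $(\fa:z)\omega_0/\fa\omega_0$, for
$\alpha\in[0,p)^{N-1}$. If $h\in U^l$ and $|\alpha|\ge l-i+c_0$, this form is
regular on $\tX$, so its class is zero.
\end{proof}

Let $\psi'$ be the mean colength of the $B'$-module $\gr T'\supset\bar B'$.
Put
$$D(\sigma)=\frac1{v_{n-1}}\int\Big(k+\sigma-\frac{N-1}2\Big)\psi'(k)\phi(k)\,dk.$$
This is an affine function of $\sigma$. Up to $o(1)$ its slope is
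$\tau=q/v_{n-1}$, and $\tau\le1$ by Proposition \ref{P.Cube}(1).

\begin{Lemma}\label{L.Phi}
If $n\ge3$, $\sigma\ge0$ and $h=\frac{n-1}2-\sigma>0$, then
$$D(\sigma)\lesssim\Phi(\sigma):=\frac r{12M_{n-1}}
\Big(\frac{r(n-2)}{12h}\Big)^{n-2}\le\frac16\Big(\frac{n-2}{6h}\Big)^{n-2}.$$
\end{Lemma}
\begin{proof}
The integrand changes sign at $k_0=\frac r2+h$. We may assume $k_0<r$, since
otherwise $D\le0$. Write $\psi'(k_0)=V_{n-1}(k_0-x)$ with $x\le k_0$. By
Proposition \ref{P.Cube}(1), $\psi'(k)\gtrsim V_{n-1}((k-x)_+)$ for $k<k_0$,
and the reverse inequality holds for $k>k_0$. Put
$u^{n-1}=\E(S-x)_+^{n-1}$. By \eqref{stein} and H\"older's inequality,
$$M_{n-1}D(\sigma)\lesssim\E\big[(S-k_0)(S-x)_+^{n-1}\big]
\le\tfrac{r(n-1)}{12}u^{n-2}-hu^{n-1}.$$
Maximize over $u$. The last inequality of the lemma follows from
$M_{n-1}\ge(r/2)^{n-1}$.
\end{proof}

Fix $s\ge1$. For $0<j<\min(s,r)$ write the mean colength of
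$\gr(T^*\cap U^{[s]})$ at $j$ in the form $V_n(j)-g(j)V_{n-1}(j)$. The next
proposition bounds the gain $g$ from both sides. Put
$$\pi(j)=\frac1{v_{n-1}}\int_j^rV_{n-1}\,\phi .$$

\begin{Proposition}\label{P.Gain}
(1) \ $\pi(j)\,g(j)\lesssim\delta+D(s-j)$.

(2) For $0<k\le s$ with $k<r$,
$$e_{n-1}\int_0^k\Big(G_\theta(j,s-j)-\eta(j)g(j)-(1-\eta(j))(s-j)\Big)
\frac{j^{N-2}\,dj}{(N-2)!}\lesssim q\,\frac{(s-1)^N}{N!}.$$
\end{Proposition}
\begin{proof}
(1) Put $l=[s]-[j]$, $\sigma=s-j$ and $Z_i=\bar P_i\cap T^*\cap U^{i+l}$. By
Lemma \ref{L.U}(1), the images $W_i\subset\bar A_i$ of the $Z_i$ form a
$B$-module $W\supset\bar B$, and $\psi_W(j)=V_n(j)-g(j)V_{n-1}(j)$. In
particular $g(j)\gtrsim0$. For $b\ge0$ the function $(k^n-bk^{n-1})^{1/n}$ has
slope at least $1$ on $k>b$. So Proposition \ref{P.Cube}(1) gives
$\psi_W(k)\lesssim V_n(k)-g(j)V_{n-1}(k)$ for $k\ge j$. Hence
\begin{equation}\label{prop}
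\int\psi_W\,\phi\lesssim v_n-\pi(j)g(j)\,v_{n-1}.
\end{equation}

Now we compare $Z_i$ with $Z_{i+1}$. The kernel and the cokernel of $z$ on
$\bar P_i/Z_i$ have the same length. This length is at least
$\ell(\bar P'_i/\bar P'_i\cap T')$. If $w\in\bar P_i$ and $zw\in Z_i$, then
$w\in U^{i+l+1}\cap T_p$. Such a $w$ lies in $Z_{i+1}$ as soon as it lies in
$T^*$. By Lemma \ref{L.U}(2),
\begin{multline*}
\ell(\bar P_{i+1}/Z_{i+1})\le\ell(\bar P_i/Z_i)+\ell(\bar A_{i+1}/W_{i+1})
-\ell(\bar P'_i/\bar P'_i\cap T')\\
+q\cdot\#\{\alpha\in[0,p)^{N-1}:|\alpha|<i+l-p+c\}.
\end{multline*}
Sum over $i<mp$, for a fixed $m>N$, and divide by $p^N$. At the end
$\bar P_i=\bar\cH$, so the left side is at least $p_g-q$. The negative terms
contribute $-\int(m-k)\psi'\phi$. The mean of $|\alpha|/p$ tends to
$\frac{N-1}2$, so the last terms contribute at most
$q(m+\sigma-1-\frac{N-1}2)+o(1)$. Since $\int\psi'\phi\to q$, we obtain
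$$p_g\lesssim\int\psi_W\,\phi+v_{n-1}D(\sigma).$$
Together with \eqref{prop} this proves (1).

(2) Apply Proposition \ref{P.Lift} with $m=[k]$ and $l=[s]$. By Lemma
\ref{L.U}(1), $L_i$ maps into $U^0$, so the lifts $w$ map into $U^l$. Hence
$\ell(\bar P_m/\bar P_m\cap U^l)\le\sum_{i\le m}\ell(\bar A_i/\bar W_i)$. By
Proposition \ref{P.Cube}(2) and Lemma \ref{L.Gamma}, this sum divided by $p^N$
is
$$\lesssim\int_0^k\Big(V_n-G_\theta V_{n-1}
-(1-\eta)\big(V_n-(s-j)V_{n-1}\big)\Big)\frac{j^{r-1}\,dj}{(r-1)!}.$$
Summing Lemma \ref{L.U}(2) over $i\ge p-1$ gives
$p^{-N}\ell(U^l/U^l\cap T^*)\lesssim q(s-1)^N/N!$. On the other hand, by the
definition of $g$,
$$p^{-N}\ell(\bar P_m/\bar P_m\cap U^l\cap T^*)
=\int_0^k\eta\,(V_n-gV_{n-1})\frac{j^{r-1}\,dj}{(r-1)!}+o(1).$$
It remains to note that $V_{n-1}(j)\,j^{r-1}/(r-1)!=e_{n-1}j^{N-2}/(N-2)!$.
\end{proof}

\section{The proof of the theorem}\label{Sec.Proof}
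By \eqref{goal} and Corollary \ref{C.Mu}, it is enough to show
$\delta>\kappa_\theta:=\kappa(1-\theta\beta)$, where $0<\theta\le1$.

\vspace{2mm}

{\bf Step 1.} Choose $1\le k\le s$ with $k<r$. Let $\bE$ be the mean over
$j\in[0,k]$ with density $(N-1)j^{N-2}/k^{N-1}$. Write $G_\theta$ for
$G_\theta(j,s-j)$, and put
$$\sigma=\bE[s-j],\quad\ep=\bE[1-\eta],\quad\alpha=\bE[(1-\eta)(s-j)],\quad
\zeta=\frac{(s-1)^N}{2^{n-1}Nk^{N-1}}.$$
The function $\pi$ decreases from $\pi(0)=1$. So on $[0,k]$ it is an average
of indicator functions of intervals $[0,k']$, and we may insert it as a weight
in Proposition \ref{P.Gain}(2). Using part (1) of that proposition and
$e_{n-1}\ge2^{n-1}v_{n-1}$, we get
\begin{equation}\label{master}
\bE[\pi G_\theta]\lesssim\bE\big[\eta\,(\delta+D(s-j))\big]+\alpha+\tau\zeta .
\end{equation}

{\bf Step 2.} We bound the left side of \eqref{master}. One has
$$G_1=\frac jn\Big(1-\big(2-\tfrac sj\big)_+^n\Big)\le\frac jn,\qquad
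1-\pi(j)\le\frac{j^{N-1}}{(N-1)(r-1)!\,M_{n-1}}.$$
Therefore
\begin{equation}\label{H}
\bE[\pi G_1]\ge H:=\bE[G_1]-\frac{k^N}{n(2N-1)(r-1)!\,M_{n-1}} .
\end{equation}
Put $u=(2-s/j)_+\le j/s$ and $\nu=\frac{n-1}2$. The function $G_\theta$ is
convex in $\theta$, with derivative $-G_1+(s-j)u^{n-1}$ at $\theta=1$. The
inequality of arithmetic and geometric means gives $G_1\ge(s-j)u^\nu$. Hence
$$G_\theta\ge G_1+(1-\theta)\,G_1\big(1-(j/s)^\nu\big).$$
The ratio $\pi G_1/j$ is non-increasing. So the mean of $(j/s)^\nu$ with the
weight $\pi G_1$ is at most its mean with the weight $j$. We conclude that
$$\bE[\pi G_\theta]\ge H_\theta:=H\big(1+(1-\theta)\chi\big),\qquad
\chi=1-\Big(\frac ks\Big)^\nu\frac N{N+\nu}.$$

{\bf Step 3: small codimension.} Since $D$ is affine with slope $\tau$,
\eqref{master} and Lemma \ref{L.Phi} give, as $p\to\infty$,
\begin{equation}\label{small}
\delta\ge\delta_\theta:=\frac{H_\theta-\alpha}{1-\ep}
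-\Phi\Big(\frac{\sigma-\alpha+\zeta}{1-\ep}\Big).
\end{equation}
Both $\delta_\theta$ and $\kappa_\theta$ are affine in $\theta$. So it is
enough to find $k,s$ with $\delta_1>\kappa_1$ and $\delta_0>\kappa_0$. Table
\ref{T1} does this. All its rows have $k\le2$, so by \eqref{eta} the numbers
$H,\ep,\alpha$ come from integrals of explicit polynomials. In both tables the
$\delta$'s are rounded down and the $\kappa$'s up; the other computed columns
are approximate intermediate values.

\begin{table}[ht]\small
\begin{tabular}{cc|cc|cccc|cc|cc}
$n$&$r$&$k$&$s$&$H$&$\ep$&$\alpha$&$\Phi$&$\delta_1$&$\kappa_1$&$\delta_0$&$\kappa_0$\\\hline
4&2&1&1.5&.1894&0&0&.0178&.171&.158&.278&.276\\
&3&1.3&1.8&.2496&.0621&.0352&.0214&.207&.200&.338&.319\\
&4&1.5&2&.2917&.0710&.0416&.0229&.246&.232&.388&.348\\
&5&1.7&2.25&.3352&.0774&.0503&.0273&.281&.258&.440&.368\\
&6&1.9&2.5&.3764&.0833&.0591&.0324&.313&.279&.487&.384\\\hline
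5&2&1&1.7&.1639&0&0&.0065&.157&.146&.277&.242\\
&3&1.25&1.85&.2115&.0461&.0302&.0065&.183&.172&.324&.287\\
&4&1.45&2&.2458&.0584&.0365&.0065&.215&.202&.364&.318\\
&5&1.6&2.2&.2751&.0525&.0359&.0078&.244&.227&.406&.340\\
&6&1.75&2.4&.3033&.0490&.0362&.0093&.271&.248&.446&.358\\
&7&1.9&2.6&.3310&.0469&.0372&.0110&.297&.266&.485&.372\\\hline
6&2&1&2&.1421&0&0&.0031&.138&.118&.261&.216\\
&3&1.25&1.75&.1800&.0503&.0278&.0012&.158&.153&.284&.261\\
&4&1.4&2&.2066&.0457&.0304&.0018&.182&.181&.328&.293\\
&5&1.6&2.2&.2360&.0553&.0376&.0020&.207&.204&.365&.317\\
&6&1.75&2.4&.2599&.0512&.0376&.0025&.231&.224&.402&.336\\
&7&1.9&2.6&.2836&.0487&.0384&.0029&.254&.241&.438&.351\\
&8&2&2.8&.3027&.0391&.0348&.0039&.274&.257&.474&.363
\end{tabular}
\caption{The bound \eqref{small}.}\label{T1}
\end{table}

{\bf Step 4: the other codimensions.} Both $\eta$ and $s-j$ are non-increasing
in $j$, and $\tau\le1$. By Chebyshev's inequality, the right side of
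\eqref{master} can only grow if $s-j$ is replaced by its mean $\sigma$, in $D$
and in $\alpha$ together. Hence
\begin{equation}\label{large}
\delta\ge\frac{H_\theta-\ep\sigma-\zeta}{1-\ep}-\Phi(\sigma).
\end{equation}
As $H_\theta\le\sigma$, this remains true with $\ep$ replaced by any upper
bound less than $1$.

We now fix $a=\bE[j]$ and $\sigma\le1$, and let $r$ vary. Thus $s=a+\sigma$
and $k=aN/(N-1)$, and the variance of $j$ is $a^2/(N^2-1)$. With $w=s/j\ge1$,
$$-\frac{d^2G_1}{dj^2}=\frac{n-1}s\,w^3(2-w)_+^{n-2}\le\frac{c_n}s,\qquad
c_4=\tfrac{10}3,\quad c_n=n-1\ \ (n\ge5).$$
Together with \eqref{eta} this gives
\begin{gather*}
\bE[G_1]\ge\frac an\Big(1-\big(1-\tfrac\sigma a\big)^n\Big)
-\frac{c_na^2}{2s(N^2-1)},\\
\ep\le(N-1)\Big(1-\frac1k\Big)^r,\qquad
\zeta\le\frac a{e(N-1)2^{n-1}}\Big(\frac{s-1}a\Big)^N .
\end{gather*}
For $\Phi$ we use the last bound of Lemma \ref{L.Phi}, which does not depend
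on $r$. The three bounds above, the last term of \eqref{H}, and $\chi$ all
improve as $r$ grows. So in each range of Table \ref{T2} it is enough to
evaluate \eqref{large} at the smallest $r$; we again call the result
$\delta_\theta$. The entries $\kappa_1,\kappa_0$ are upper bounds on the whole
range. They use the exact $\kappa$ for $r\le11$, and
$\kappa\le\frac{3r+n-1}{6(N-1)}$ beyond that. This proves the theorem for
$n=4,5,6$.

\begin{table}[ht]\small
\begin{tabular}{cc|cc|cc|cc|cc}
$n$&$r$&$a$&$\sigma$&$H$&$\ep$&$\delta_1$&$\kappa_1$&$\delta_0$&$\kappa_0$\\\hline
4&7--8&1.85&.8&.3957&.0880&.316&.313&.49&.41\\
&9--13&2.2&.85&.4561&.0897&.369&.365&.55&.44\\
&14--30&3.1&.9&.5660&.1050&.470&.430&.66&.47\\
&$\ge31$&5&.9&.6791&.0420&.61&.5&.61&.5\\\hline
5&8--9&1.9&.9&.3492&.0586&.297&.295&.49&.40\\
&10--14&2.25&.95&.4069&.0659&.347&.345&.56&.43\\
&15--30&3.1&1&.5198&.0785&.453&.411&.69&.47\\
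&$\ge31$&5&1&.6659&.0430&.62&.5&.62&.5\\\hline
6&9&2&.9&.3087&.0489&.272&.270&.46&.38\\
&10--11&2.2&.95&.3393&.0581&.294&.293&.50&.40\\
&12--15&2.5&1&.3834&.0573&.337&.330&.56&.42\\
&16--30&3.1&1&.4546&.0582&.412&.395&.65&.46\\
&$\ge31$&5&1&.6073&.0439&.58&.5&.58&.5
\end{tabular}
\caption{The bound \eqref{large}, with the estimates of Step 4.}\label{T2}
\end{table}

{\bf Step 5: $n\ge7$ and $r\ge3n\log n$.} Take $a=n$ and $\sigma=1$ in Step 4.
Then $\bE[G_1]\ge1-\frac1e-\frac{n^2}{2N^2}>0.621$. Since $k\le r/5$, the last
term of \eqref{H} is below $0.001$. Since $r/k\ge(r-1)/n$,
$$\ep\le e^{1/n}(n+r)e^{-r/n}\le e^{1/n}\,\frac{1+3\log n}{n^2}<0.17 .$$
Finally $\zeta<0.001$ and $\Phi(1)<0.003$. So \eqref{large} gives
$\delta>0.53>\kappa$, and the theorem is proved. \qed

\end{document}
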